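\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{set}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}

\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\cE{{\mathcal E}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[A quadratic version of Ran's theorem]{Rank $2$ bundles on Fano manifolds and a quadratic version of Ran's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth codimension two subvariety of $\P^n$, $n\geq 6$, is a complete intersection if it lies on a hypersurface of degree at most $(n-2)^2/16$. For large $n$ the bound can be raised to $(n-2)^2/4$, and lying on a hypersurface of degree at most $n^4$ forces the subvariety to be a numerical complete intersection. The main step is a splitting criterion, quadratic in the index, for non stable rank two bundles on Fano manifolds with $b_2=b_4=1$. An unstable Fano bundle on a sevenfold shows that the hypothesis on $b_4$ cannot be removed.
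\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Hartshorne's Conjecture (cf. \cite{Ha}) predicts that a smooth subvariety $Y\subset\P^n$ of codimension two is a complete intersection when $n\geq 7$. Equivalently, rank two vector bundles on these spaces should split. The conjecture is open, and much of what is known takes the form of lower bounds for the invariants of a counterexample.

The basic result of this kind is due to Ran (cf. \cite{R}): a counterexample lies on no hypersurface of degree $s\leq n-2$. It requires a single equation of $Y$, and nothing about the others. To our knowledge its refinements (see for instance \cite{EF}) remain linear in $n$. Other invariants have been bounded by Ballico and Chiantini, and by Holme and Schneider (cf. \cite{BC,HS,Ho}). Mu\~noz, Occhetta and Sol\'a Conde (cf. \cite{MOS}) placed the problem in the setting of a rank two bundle $\cE$ on a Fano manifold $X$, and measured the complexity of $\cE$ by the slope $\tau$ of the nef cone of $\P(\cE)$. They showed that a non stable indecomposable bundle satisfies a lower bound for $\tau$ that is linear in the index of $X$. For a counterexample $Y$ with positive discriminant, they bounded the first Chern class of the normal bundle from below by a function of order $n^{3/2}$.

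In this paper we replace the linear bound in Ran's theorem by a quadratic one.

\begin{theorem}\label{thm:main}
Let $Y\subset\P^n$, $n\geq 6$, be a smooth complex subvariety of codimension two, contained in a hypersurface of degree $s$.
\begin{enumerate}
\item If $s\leq (n-2)^2/16$, then $Y$ is a complete intersection.
\end{enumerate}
Moreover, there is an absolute constant $n_0$ such that, for $n\geq n_0$:
\begin{enumerate}
\item[(2)] if $s\leq (n-2)^2/4$, then $Y$ is a complete intersection;
\item[(3)] if $s\leq n^4$, then $Y$ is a numerical complete intersection.
\end{enumerate}
\end{theorem}

This does not settle the conjecture: about subvarieties with no equation in the stated range of degrees we prove nothing.

The proof combines two classical ideas which have been used separately. The first is the positivity of the Segre classes of a nef bundle, exploited in \cite{HS} and \cite[Sect.~4]{MOS}. The second goes back to Barth and Van de Ven (cf. \cite{BV}, \cite{R}, \cite[Thm.~10.5]{APW}, \cite[Sect.~5]{MOS}): the splitting type of a non stable indecomposable bundle must jump in every complete family of lines through a general point. Each idea gives a bound of order $n$. Our observation is that the two bounds can be multiplied. We stop the jumping process halfway, when the jumping lines still sweep out a cone of dimension about $n/2$. On this cone the instability of the bundle has grown by about $n$, and we apply positivity there.

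The paper is organized as follows. In Section \ref{sec:slopes} we attach a slope to every effective cycle on $\P(\cE)$ and compare it with the nef cone. In Section \ref{sec:cones} we construct cycles whose dimension and slope are both large. This leads in Section \ref{sec:split} to a splitting criterion on Fano manifolds which is quadratic in the index (Theorem \ref{thm:fano}). There we also show that this criterion, and the stability theorem for Fano bundles \cite[Thm.~6.3]{MOS}, fail without the hypothesis $b_4=1$ (Example \ref{ex:G2}). Section \ref{sec:disc} contains the arithmetic estimates needed for stable bundles, and Theorem \ref{thm:main} is proved in Section \ref{sec:hart}.

\subsection{Setup}\label{ssec:setup}
We work over the complex numbers, in the following situation.

\begin{set}\label{setup}
$X$ is a Fano manifold of dimension $n\geq 2$ and index $i_X$, with $\Pic(X)=\Z H_X$, $H_X$ ample, and $b_4(X)=1$. The bundle $\cE$ has rank two, and is not necessarily normalized. In rational cohomology we write $c_1(\cE)=c_1H_X$ and $c_2(\cE)=c_2H_X^2$, and we set $\Delta:=c_1^2-4c_2$.
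\end{set}

Let $\pi:\P(\cE)\to X$ be the Grothendieck projectivization and $L$ its tautological class. The pull-back of $H_X$ to any variety over $X$ is denoted by $H$. The relative canonical class $K:=c_1H-2L$ does not change when $\cE$ is twisted, and it satisfies the Chern--Wu relation
\begin{equation}\label{eq:CW}
K^2=\Delta H^2 .
\end{equation}
As in \cite{MOS}, $\tau$ is the smallest real number for which $\tau H-K$ is nef.

Let $\beta$ be the smallest integer with $H^0(\cE(\beta))\neq 0$. We fix a nonzero section $\varphi$ of $\cE(\beta)$, and set
$$\rho:=c_1+2\beta .$$
The bundle $\cE$ is stable if and only if $\rho>0$. When $\rho\leq 0$, this number is the slope of the pseudoeffective cone of $\P(\cE)$ (cf. \cite[Sect.~3]{MOS}), which explains the notation.

The zero scheme $Z$ of $\varphi$ is empty or has pure codimension two. If it is empty then $\cE$ splits, because line bundles on $X$ have no first cohomology. The class of $Z$ is $\frac14(\rho^2-\Delta)H_X^2$, so that
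\begin{equation}\label{eq:Z}
\rho^2>\Delta\quad\mbox{whenever $\cE$ is indecomposable.}
\end{equation}
We will also use the fact that a stable rank two bundle on $\P^n$ has $\Delta<0$ (cf. \cite[Cor.~1]{Bt}). For rational curves we follow \cite{K}.

\section{Slopes of cycles and the nef cone}\label{sec:slopes}

\begin{definition}
Let $\Gamma$ be an effective cycle of dimension $m\geq 1$ on $\P(\cE)$ with $H^m\cdot\Gamma>0$. We call such a cycle {\it horizontal}, and define its {\it slope} as
$$\sigma(\Gamma):=\frac{K\cdot H^{m-1}\cdot\Gamma}{H^m\cdot\Gamma}.$$
\end{definition}

\begin{example}\label{ex:divisor}
The section $\varphi$ defines an effective divisor on $\P(\cE)$ of class $\frac12(\rho H-K)$. Since $K\cdot H^n=-2H_X^n$ and $K^2\cdot H^{n-1}=0$, this divisor is a horizontal cycle of dimension $n$ and slope $-\rho$.
\end{example}

The slope of a horizontal cycle is at most $\tau$. The next proposition shows that it must be much smaller if the cycle has large dimension. For the divisor above, inequalities of this type appear in \cite[Sect.~4]{MOS}. We write $\Delta_+:=\max(\Delta,0)$.

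\begin{proposition}\label{prop:slope}
Let $(X,\cE)$ be as in Setup \ref{setup}, and let $\Gamma$ be a horizontal cycle of dimension $m$ and slope $\sigma$. Let $t$ be a real number such that $tH-K$ is nef on the support of $\Gamma$. Then $t\geq\sigma$, and:
\begin{enumerate}
\item[(a)] if $\sigma>\sqrt{\Delta_+}$, then $t\geq\sigma+(m-1)\sqrt{\sigma^2-\Delta_+}$;
\item[(b)] if $\Delta>0$ and $\sigma>\sqrt\Delta$, then
$$\left(\frac{t+\sqrt\Delta}{t-\sqrt\Delta}\right)^m\leq\frac{\sigma+\sqrt\Delta}{\sigma-\sqrt\Delta}\,;$$
\item[(c)] if $\Delta<0$, then $t\geq\sigma+(m-1)\sqrt{-\Delta}/\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0\leq j\leq m$ set $u_j:=(tH-K)^j\cdot H^{m-j}\cdot\Gamma$. These numbers are nonnegative, $u_0>0$, and $u_1/u_0=t-\sigma$. This proves $t\geq\sigma$. By (\ref{eq:CW}),
$$u_{j+1}=2t\,u_j-(t^2-\Delta)\,u_{j-1},\qquad 1\leq j<m.$$
Whenever $u_{j-1}>0$ define $x_j:=t-u_j/u_{j-1}$, so that $x_j\leq t$ and $x_1=\sigma$.

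In each of the three cases we have $x^2>\Delta$ for all $x\geq\sigma$. Suppose that $j<m$, and that $x_j$ is defined and is at least $\sigma$. The recurrence gives
$$0\leq \frac{u_{j+1}}{u_{j-1}}=(t-x_j)^2-(x_j^2-\Delta).$$
Hence $x_j<t$, that is $u_j>0$, and
\begin{equation}\label{eq:rec}
x_{j+1}=x_j+\frac{x_j^2-\Delta}{t-x_j}=\frac{t\,x_j-\Delta}{t-x_j}.
\end{equation}
By induction $x_1,\dots,x_m$ are all defined, and $\sigma=x_1<\dots<x_m\leq t$.

(a) Set $c:=\sqrt{\sigma^2-\Delta_+}$, so that $0<c\leq\sigma$. For $x\geq\sigma$ we have
$$x^2-\Delta\geq (x-\sigma)^2+2\sigma(x-\sigma)+c^2\geq (x-\sigma+c)^2 .$$
Put $y_j:=x_j-\sigma+c$ and $T:=t-\sigma+c$. Then (\ref{eq:rec}) yields $y_{j+1}\geq Ty_j/(T-y_j)$, that is $1/y_{j+1}\leq 1/y_j-1/T$. Since $y_1=c$ and $y_m\leq T$, we get $1/T\leq 1/c-(m-1)/T$. Thus $T\geq mc$, as required.

(b) The function $R(x):=(x-\sqrt\Delta)/(x+\sqrt\Delta)$ is positive and increasing for $x>\sqrt\Delta$, and (\ref{eq:rec}) reads $R(x_{j+1})=R(x_j)/R(t)$. From $R(x_m)\leq R(t)$ we obtain $R(\sigma)\leq R(t)^m$.

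(c) Set $y:=\sqrt{-\Delta}$, and let $\theta_j,\psi\in(0,\pi)$ be the arguments of $x_j+iy$ and $t+iy$. By (\ref{eq:rec}),
$$(x_j+iy)(t-iy)=(t-x_j)(x_{j+1}+iy),$$
so $\theta_{j+1}=\theta_j-\psi$. Since $x_m\leq t$ we have $\theta_m\geq\psi$, and therefore $\psi\leq\theta_1/m$. Using the concavity of the sine on $[0,\pi]$, we conclude that
$$\frac{t-\sigma}{y}\geq\cot\frac{\theta_1}{m}-\cot\theta_1=\frac{\sin\big((1-\frac1m)\theta_1\big)}{\sin\theta_1\,\sin(\theta_1/m)}\geq\frac{1-\frac1m}{\theta_1/m}\geq\frac{m-1}{\pi}.\qedhere$$
\end{proof}

\section{Cones of multisecant rational curves}\label{sec:cones}

In this section we make the following assumptions.

\begin{set}\label{setup2}
$(X,\cE)$ is as in Setup \ref{setup}, with $\cE$ indecomposable and not stable. We denote by $\cM$ a dominating family of rational curves on $X$, of $H_X$-degree $\mu$, such that $\cM_x$ is proper for general $x\in X$. We set $p:=i_X\mu-2$.
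\end{set}

Any dominating family of minimal degree has the required property. On $\P^n$ we take the family of lines, so that $\mu=1$ and $p=n-1$.

Fix a general point $x\in X$; in particular $x\notin Z$. Let $W$ be an irreducible component of the normalized space of curves of $\cM$ pointed at $x$. It is a projective variety of dimension $p$. It carries a $\P^1$-bundle $U\to W$, an evaluation morphism $\ev:U\to X$, and a section contracted by $\ev$ to $x$ (cf. \cite[II.2, II.3]{K}). For $\P^n$, the morphism $\ev$ is the blow-up of $x$.

Given a smooth projective variety $B$ and a morphism $B\to W$ which is generically finite onto its image, we denote by $U_B\to B$ the induced $\P^1$-bundle. We will use two standard facts.
\begin{itemize}
\item[(F1)] We have $H^{\dim B+1}>0$ on $U_B$. Indeed, by bend and break (cf. \cite[II.5]{K}) only finitely many curves of $W$ pass through a given point other than $x$. So $U_B\to X$ is generically finite onto its image.
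\item[(F2)] If a divisor $D$ on $U_B$ has degree $k$ on the fibers and is disjoint from the contracted section, then $D\equiv (k/\mu)H$. Indeed, $\mu D-kH$ has degree zero on the fibers, so it comes from $B$, and it is trivial on the section.
\end{itemize}

Since $\varphi(x)\neq 0$, the section $\ev^*\varphi$ does not vanish identically on any fiber of $U\to W$. For $w\in W$ let $k(w)$ be the length of its zero scheme on the fiber over $w$. The function $k$ is upper semicontinuous. The next lemma is the form that the jumping argument of \cite{BV}, \cite{APW} and \cite{MOS} takes here.

\begin{lemma}\label{lem:jump}
The function $k$ is not constant on any complete curve in $W$.
\end{lemma}

\begin{proof}
Assume that it has constant value $k$ on an irreducible complete curve, with normalization $B$. The zero scheme $D$ of $\varphi$ on the ruled surface $U_B$ is finite over $B$, with fibers of constant length. Hence it is flat over $B$, and so it is a (possibly empty) Cartier divisor. The pull-back of $\cE(\beta)$, twisted by $-D$, then has a nowhere vanishing section, and its second Chern class is zero. By (F2) this means
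$$\left(\Big(\frac k\mu\Big)^2-\rho\,\frac k\mu+\frac{\rho^2-\Delta}{4}\right)H^2=0\quad\mbox{on }U_B .$$
The first factor is positive by $\rho\leq 0$ and (\ref{eq:Z}), and the second by (F1). This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:cones}
In Setup \ref{setup2}, for every $j=0,\dots,p$ there is a horizontal cycle $\Gamma_j$ on $\P(\cE)$ with
$$\dim\Gamma_j=p+1-j,\qquad \sigma(\Gamma_j)\geq-\rho+\frac{2j}{\mu}.$$
\end{proposition}

\begin{proof}
We first construct irreducible closed subsets $W_j\subset W$ of dimension $p-j$ on which the generic value $k_j$ of $k$ is at least $j$. Take $W_0=W$. Given $W_j$ with $j<p$, consider its proper closed subset $\{k>k_j\}$. If this were empty or of codimension at least two, a general complete intersection curve in $W_j$ would avoid it, contradicting Lemma \ref{lem:jump}. So it has a component $W_{j+1}$ of codimension one, and $k_{j+1}\geq k_j+1$.

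Now let $B\to W_j$ be a resolution of singularities, and set $q:=\dim U_B=p+1-j$. Let $D$ be the divisorial part of the zero scheme of $\varphi$ on the smooth variety $U_B$. The residual zero scheme has codimension at least two, so it misses the general fiber. Thus $D$ has degree $k_j$ on the fibers. It is disjoint from the contracted section, hence $D\equiv(k_j/\mu)H$ by (F2).

Choose a birational morphism $U'\to U_B$, with $U'$ smooth and projective, such that the zero scheme of $\varphi$ on $U'$ is a divisor $D'$. Its push-forward to $U_B$ is $D$. On $U'$ we have an exact sequence of vector bundles
$$0\to\cO(D')\longrightarrow\cE(\beta)_{U'}\longrightarrow\cO(\rho H-D')\to 0 .$$
It defines a morphism $g:U'\to\P(\cE)$ over $X$, with $g^*K=2D'-\rho H$. By (F1), $\Gamma_j:=g_*[U']$ is a horizontal cycle of dimension $q$. By the projection formula, computing on $U_B$,
$$\sigma(\Gamma_j)=\frac{(2D-\rho H)\cdot H^{q-1}}{H^q}=-\rho+\frac{2k_j}{\mu}.\qedhere$$
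\end{proof}

\begin{remark}
The splitting type of $\cE$ keeps jumping along $W_j$. The point of the proof is that these further jumps only produce zeroes of $\varphi$ in codimension two, away from the vertex. Therefore they do not lower the slope of the cone.
\end{remark}

\section{Splitting criteria}\label{sec:split}

We will apply Proposition \ref{prop:slope} through the following consequence.

\begin{lemma}\label{lem:product}
Let $(X,\cE)$ be as in Setup \ref{setup}, with $\cE$ indecomposable and not stable. Let $\Gamma$ be a horizontal cycle of dimension $m$ and slope $\sigma\geq-\rho$, and assume that $tH-K$ is nef on its support. Then
$$t+\rho\geq m\,(\sigma+\rho).$$
\end{lemma}

\begin{proof}
If $\sigma=-\rho$, this is the inequality $t\geq\sigma$. Otherwise $\sigma>|\rho|\geq\sqrt{\Delta_+}$ by (\ref{eq:Z}), and
$\sqrt{\sigma^2-\Delta_+}\geq\sqrt{\sigma^2-\rho^2}\geq\sigma+\rho$.
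We conclude by Proposition \ref{prop:slope}(a).
\end{proof}

\begin{theorem}\label{thm:fano}
Let $(X,\cE)$ be as in Setup \ref{setup}, with $\cE$ not stable, and let $\mu$ be the degree of a dominating family $\cM$ of rational curves with $\cM_x$ proper for general $x$. If
$$\tau+\rho<\frac{2}{\mu}\left\lfloor\frac{(i_X\mu-1)^2}{4}\right\rfloor,$$
then $\cE$ is a direct sum of line bundles.
\end{theorem}

\begin{proof}
If $\cE$ is indecomposable, Proposition \ref{prop:cones} and Lemma \ref{lem:product} give
\begin{equation}\label{eq:allj}
\tau+\rho\geq\frac{2}{\mu}\,j\,(p+1-j),\qquad 0\leq j\leq p .
\end{equation}
Take $j=\lfloor(p+1)/2\rfloor$ and recall that $p+1=i_X\mu-1$.
\end{proof}

\begin{remark}
The extreme case $j=p$ of (\ref{eq:allj}) is the inequality $\tau+\rho\geq 2i_X-4/\mu$, obtained for unstable bundles in \cite[Thm.~5.7]{MOS}.
\end{remark}

By \cite[Thm.~6.3]{MOS}, an indecomposable Fano bundle on a manifold as in Setup \ref{setup} is stable, apart from one semistable bundle on $\P^2$. Both that result and Theorem \ref{thm:fano} depend on the hypothesis $b_4(X)=1$.

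\begin{example}\label{ex:G2}
Let $X$ be Pasquier's horospherical variety of type $G_2$. We use the following facts (cf. \cite{Pa}, \cite[Sect.~1]{GPPS}). It is a Fano manifold of dimension $7$, Picard number one and index $4$. One of its closed $G_2$-orbits is a five-dimensional quadric $Z$, on which $H_X$ is the hyperplane class. The blow-up of $X$ along $Z$ is a $\P^2$-bundle over the other closed orbit, and the projection is given by the hyperplanes containing $Z$. In particular $\cI_Z(1)$ is globally generated.

By adjunction the normal bundle of $Z$ has determinant $\cO_Z(-1)$. Since $H^2(\cO_X(1))=0$, the Hartshorne--Serre construction provides a vector bundle
$$0\to\cO_X\longrightarrow\cE\longrightarrow\cI_Z(-1)\to 0 .$$
Here $c_1=\rho=-1$, so $\cE$ is not semistable. It is indecomposable, because a section of $\cO_X(a)\oplus\cO_X(b)$ can have a nonempty zero locus of codimension two only when $a,b>0$. On the other hand $\cE(2)$ is globally generated. Hence $\tau\leq 3<i_X$, so $\P(\cE)$ is a Fano manifold.

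Thus $\cE$ is an unstable indecomposable Fano bundle. It has $\tau+\rho\leq 2$, whereas the bound in Theorem \ref{thm:fano} is at least $4$ for $i_X=4$.
\end{example}

\section{The discriminant of a bundle on $\P^n$}\label{sec:disc}

The cones of Section \ref{sec:cones} need not have positive slope when $\cE$ is stable. In that case we use Proposition \ref{prop:slope}(c), together with a lower bound for $|\Delta|$ coming from Schwarzenberger's integrality conditions. These conditions are also the arithmetic input of \cite{HS}.

Throughout this section $X=\P^n$, and $\Delta$ is not the square of an integer. Let $\alpha,\alpha'$ be the roots of $z^2-c_1z+c_2$, and let $\Tr$ be the trace of the quadratic field $\Q(\alpha)$. By Riemann--Roch, the Euler characteristic of the restriction of $\cE$ to a linear subspace $\P^r$ is $\Tr\binom{\alpha+r}{r}$. The polynomials $\binom{z+r}{r}$, $0\leq r\leq n$, form a $\Z$-basis of the integer valued polynomials of degree at most $n$. Therefore
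\begin{equation}\label{eq:schw}
\Tr P(\alpha)\in\Z\quad\mbox{for every integer valued polynomial $P$ of degree}\leq n .
\end{equation}

\begin{lemma}\label{lem:explicit}
If $n\geq 6$ and $\Delta<0$, then $\sqrt{-\Delta}>2(n-1)/5$.
\end{lemma}

\begin{proof}
Set $q:=n-1\geq 5$, and write $\alpha=a+iy$ with $y=\sqrt{-\Delta}/2$. Choose an integer $e$ such that the mean of the numbers $a-e-j$, $0\leq j<q$, has absolute value at most $1/2$. The mean of their squares is then at most $(q^2-1)/12+1/4$.

Let $b:=\binom{\alpha-e}{q}\neq 0$. By (\ref{eq:schw}), both $\Tr(b)$ and $\Tr(\alpha b)$ are integers. Hence $(\alpha-\alpha')b=\Tr(\alpha b)-\alpha'\Tr(b)$ is a nonzero imaginary quadratic integer, so $4y^2|b|^2\geq 1$. By the inequality between the arithmetic and geometric means,
$$(q!)^2\leq 4y^2\prod_{j=0}^{q-1}\big((a-e-j)^2+y^2\big)\leq 4y^2\left(y^2+\frac{q^2}{12}+\frac16\right)^q .$$
Assume that $y\leq q/5$. The last bracket is then at most $(\frac1{25}+\frac1{12}+\frac1{150})q^2=0.13\,q^2$. Stirling's inequality gives $(q!)^2>2\pi q\,(0.1353\,q^2)^q$. It follows that $2\pi q\,(1.04)^q<4q^2/25$, and so $(1.04)^q<q/39$. This contradicts $(1.04)^q\geq 1+q/25$.
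\end{proof}

For large $n$ much more is true, by the estimates of Burgess for character sums. We use them in the following form (cf. \cite[Thm.~1.1]{Po}): {\it for every $\varepsilon>0$ and every sufficiently large integer $N$, each nonprincipal Dirichlet character $\chi$ modulo $N$ satisfies $\chi(\ell)\notin\{0,1\}$ for some prime $\ell\leq N^{1/(4\sqrt{\mathrm e})+\varepsilon}$.}

\begin{lemma}\label{lem:burgess}
If $n$ is sufficiently large and $\Delta$ is not a square, then $|\Delta|\geq n^{13/2}$.
\end{lemma}

\begin{proof}
Since $\Delta\equiv 0,1\pmod 4$, the Kronecker symbol $\chi=\left(\frac{\Delta}{\cdot}\right)$ is a nonprincipal real character modulo $|\Delta|$. Let $\ell$ be a prime with $\chi(\ell)=-1$. We claim that $\ell\geq n$.

We have $\Z[\alpha]/(\ell)\cong\F_{\ell^2}$, and $\alpha^\ell-\alpha$ is nonzero in this field. If $\ell+1\leq n$, we may apply (\ref{eq:schw}) to $(z^\ell-z)/\ell$ and $z(z^\ell-z)/\ell$. This shows that $\alpha^\ell-\alpha$ is orthogonal to $1$ and $\alpha$ for the trace form of $\F_{\ell^2}$ over $\F_\ell$. That form is nondegenerate, so the claim follows.

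Every fixed nonsquare $\Delta$ admits a prime with $\chi(\ell)=-1$. Hence $|\Delta|$ exceeds any given bound once $n$ is large. Since $4\sqrt{\mathrm e}>13/2$, the quoted theorem then provides such a prime with $\ell\leq|\Delta|^{2/13}$.
\end{proof}

\section{Applications to Hartshorne's Conjecture}\label{sec:hart}

Let $Y\subset\P^n$, $n\geq 6$, be a smooth subvariety of dimension $m:=n-2$, with normal bundle $\cN$. By the Barth--Larsen Theorem $\det\cN$ is a multiple of the hyperplane class. The Hartshorne--Serre correspondence (cf. \cite{Ha}, \cite[I.5]{OSS}) therefore gives a rank two bundle $\cE$ on $\P^n$, with $\cE_{|Y}\cong\cN$ and $c_2=\deg Y$, and an exact sequence
\begin{equation}\label{eq:serre}
0\to\cO_{\P^n}\longrightarrow\cE\longrightarrow\cI_Y(c_1)\to 0 .
\end{equation}
The variety $Y$ is a complete intersection if and only if $\cE$ splits. It is a {\it numerical complete intersection of type $(a,b)$} if $c_1=a+b$ and $c_2=ab$ with $a\leq b$ integers. This happens for some $(a,b)$ exactly when $\Delta$ is a square.

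Set $t:=c_1-2$. The bundle $\cN(-1)$ is a quotient of $T_{\P^n}(-1)_{|Y}$, so it is globally generated. Hence $tH-K=2(L-H)$ is nef on $\pi^{-1}(Y)$. Set also $s_0:=c_1+\beta$, so that
\begin{equation}\label{eq:s0}
t+\rho=2(s_0-1).
\end{equation}
By (\ref{eq:serre}), an equation of $Y$ of degree $s$ lifts to a nonzero section of $\cE(s-c_1)$. Thus {\it every hypersurface containing $Y$ has degree at least $s_0$}, and it suffices to bound $s_0$ from below.

We do not know that $tH-K$ is nef on the whole of $\P(\cE)$, and $Y$ need not contain any line. The next lemma lets us construct cycles over $\P^n$ and test them over $Y$.

\begin{lemma}\label{lem:cut}
Let $\Gamma$ be a horizontal cycle on $\P(\cE)$ of dimension $q\geq 3$. Then there is a horizontal cycle of dimension $q-2$, supported on $\pi^{-1}(Y)$, with the same slope as $\Gamma$.
\end{lemma}

\begin{proof}
The normal bundle $\pi^*\cN$ of $\pi^{-1}(Y)$ in $\P(\cE)$ is globally generated. By \cite[Thm.~12.1(a)]{Fu}, the refined intersection of $\pi^{-1}(Y)$ with $\Gamma$ is then represented by a nonnegative cycle on $\pi^{-1}(Y)$, whether or not the intersection is proper. The class of this cycle in $\P(\cE)$ is $(\deg Y)\,H^2\cdot\Gamma$, and the statement follows.
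\end{proof}

\begin{proposition}\label{prop:nonstable}
Assume that $Y$ is not a complete intersection and that $\cE$ is not stable. Then
$$s_0\geq\left\lfloor\frac{m^2}{4}\right\rfloor+1 .$$
If moreover $\Delta>0$, then
\begin{equation}\label{eq:positive}
\left(1+\frac{\sqrt\Delta}{2s_0}\right)^{m-1}<1+\sqrt\Delta .
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:cones} to the lines of $\P^n$, and then Lemma \ref{lem:cut}. For $0\leq j\leq m-1$ we obtain a horizontal cycle $\Gamma'_j$ supported on $\pi^{-1}(Y)$, of dimension $m-j$ and slope at least $-\rho+2j$. By Lemma \ref{lem:product} and (\ref{eq:s0}),
$$s_0-1\geq j\,(m-j).$$
The choice $j=\lfloor m/2\rfloor$ gives the first assertion.

Now assume that $\Delta>0$ and set $\delta:=\sqrt\Delta$, so that $-\rho>\delta$ by (\ref{eq:Z}). Proposition \ref{prop:slope}(a), applied to $\Gamma'_0$, gives $t+\rho\geq\sqrt{\rho^2-\Delta}\geq-\rho-\delta$. Therefore
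$$0<t-\delta=(t+\rho)+(-\rho-\delta)\leq 2(t+\rho)<4s_0 .$$
The slope of $\Gamma'_1$ is greater than $\delta+2$, so Proposition \ref{prop:slope}(b) gives
$$\left(1+\frac{2\delta}{t-\delta}\right)^{m-1}<\frac{2\delta+2}{2}=1+\delta .$$
These two inequalities imply (\ref{eq:positive}).
\end{proof}

\begin{proposition}\label{prop:negative}
If $\Delta<0$, then $s_0\geq 1+(m-1)\sqrt{-\Delta}/(2\pi)$.
\end{proposition}

\begin{proof}
By Example \ref{ex:divisor} and Lemma \ref{lem:cut}, $\pi^{-1}(Y)$ supports a horizontal cycle of dimension $m$ and slope $-\rho$. Apply Proposition \ref{prop:slope}(c) and (\ref{eq:s0}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that $Y$ is not a complete intersection, and recall that $s\geq s_0$.

(1) If $\cE$ is not stable, then $s>m^2/4$ by Proposition \ref{prop:nonstable}. If $\cE$ is stable then $\Delta<0$, and Proposition \ref{prop:negative} and Lemma \ref{lem:explicit} give
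$$s>1+\frac{(m-1)(m+1)}{5\pi}>\frac{m^2}{16}.$$

(3) Suppose that $\Delta$ is not a square and that $n$ is large. By Lemma \ref{lem:burgess}, $\delta:=\sqrt{|\Delta|}\geq n^{13/4}$. If $\Delta<0$, Proposition \ref{prop:negative} gives
$$s>\frac{n-3}{2\pi}\,n^{13/4}>n^4 .$$
If $\Delta>0$, then $\cE$ is not stable and (\ref{eq:positive}) holds. Keeping a single term of the binomial expansion, for $1\leq r\leq m-1$ we get
$$\left(\frac{(m-1)\,\delta}{2rs_0}\right)^r\leq\binom{m-1}{r}\left(\frac{\delta}{2s_0}\right)^r<\delta .$$
With $r=26$ this yields
$$s>\frac{n-3}{52}\,\delta^{25/26}\geq\frac{n-3}{52}\,n^{25/8}>n^4 .$$

(2) If $n$ is large and $s\leq m^2/4$, then $\Delta$ is a square by (3). Hence $\cE$ is not stable, and this contradicts Proposition \ref{prop:nonstable}.
\end{proof}

When $\Delta\geq 0$ no arithmetic is needed, and the constant $1/4$ is valid in every dimension.

\begin{corollary}\label{cor:delta}
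Let $Y\subset\P^n$, $n\geq 6$, be smooth of codimension two, with $\Delta\geq 0$. Then $Y$ is a complete intersection in each of the following cases:
\begin{enumerate}
\item $Y$ lies on a hypersurface of degree at most $(n-2)^2/4$;
\item $c_1\leq (n-2)^2/2+\sqrt\Delta$;
\item $Y$ is a numerical complete intersection of type $(a,b)$ with $a\leq (n-2)^2/4$.
\end{enumerate}
\end{corollary}

\begin{proof}
The bundle $\cE$ is not stable. If it is indecomposable, then $s_0>m^2/4$ by Proposition \ref{prop:nonstable}, which proves (1). Moreover $c_1=2s_0-\rho>m^2/2+\sqrt\Delta$ by (\ref{eq:Z}), which proves (2). Finally (3) is a special case of (2), since $c_1-\sqrt\Delta=2a$.
\end{proof}

\begin{remark}
Part (2) raises the order of the bound in \cite[Prop.~7.5]{MOS} from $n^{3/2}$ to $n^2$. Part (3) should be compared with \cite[Cor.~7.7]{MOS}, which for $b$ close to $a$ requires $a$ to be at most of order $n$.
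\end{remark}

\end{document}
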